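# Uniqueness and non-uniqueness for the continuous star equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary random measures on $\mathbb R^d$ that solve the continuous version of Mandelbrot's star equation. We prove that every solution with finite mean is a Lévy multiplicative chaos times an independent random variable, with no further assumption on the weights. This establishes a conjecture of Rhodes, Sohier and Vargas, with a first moment in place of their moment of order $1+\delta$. For regular weights of finite range we then drop the moment condition. The solution is unique up to a random factor in three of the four regimes, including both critical ones. In the fourth regime uniqueness holds among short-ranged solutions, as conjectured by Duplantier, Rhodes, Sheffield and Vargas, but it fails among ergodic solutions.

## 1. Introduction

Mandelbrot [20] introduced multiplicative cascades as a model of intermittency in turbulence and described their law by a fixed point equation, the star equation. After the work of Kahane and Peyrière [16], Durrett and Liggett [13] found all its solutions; see [4, 5, 19] for later developments. In the nonlattice case there are four kinds: the limit of the additive martingale, its critical counterpart, and the stable laws subordinated to these two.

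Cascades live on a tree and are not stationary. Their stationary counterpart is Kahane's multiplicative chaos [15], whose fixed point equation was formulated in [3, 21]. We write the scale ratio as $e^{-t}$ and absorb the normalization into the weight.

**Star scale invariance.** A stationary random measure $M$ on $\mathbb R^d$ is *$\star$-scale invariant* if, for every $t>0$,
$$
M(dx)\overset{\rm law}{=}e^{\omega_t(x)}M^t(dx),\qquad M^t\overset{\rm law}{=}M(e^t\,\cdot), \tag{1}
$$
where the *weight* $\omega_t$ is a real, stationary, stochastically continuous process independent of $M^t$.

Allez, Rhodes and Vargas [3] identified the solutions with Gaussian weights and a moment of order $1+\delta$, under a decorrelation condition. Rhodes, Sohier and Vargas [21, Theorem 16] extended this to infinitely divisible weights that are "good": they have a second exponential moment, their correlations decay at a prescribed rate, and their law is differentiable in the scale. They conjectured that goodness is superfluous.

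For solutions without moments, the four discrete types have continuous analogues [6, 12]. These were conjectured to exhaust the short-ranged lognormal solutions in [12, Section 4.1], and the good ergodic solutions in [21, Conjectures 23 and 24]. The known uniqueness theorems for critical and supercritical chaos, such as [9, 14], answer a different question: they show that a limit does not depend on the approximation used.

Theorem 3 below removes goodness and needs only a first moment. Theorems 4 and 5 settle the other two conjectures for regular weights. The main difficulty is that (1), unlike the discrete equation, does not make the pieces of $M^t$ independent. For Theorem 3 we obtain decorrelation from the continuity of the scale parameter. For Theorem 4 we prove that zooming in at a typical point is a recurrent dynamical system.

The proofs are in the appendices.

### 1.1. Notation

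Random measures are Radon, and are *nontrivial* if they are not almost surely zero. A random measure is *short-ranged* if its restrictions to two sets further apart than some fixed distance are independent. Processes are taken measurable, and ID means infinitely divisible. We put $A=[0,1)^d$, and $B(x,r)$ is an open ball. For a measure $\mu$ we write $\mu(f)=\int f\,d\mu$, and $|\mu|$ is its total mass. The essential oscillation of $f$ on $B$ is $\operatorname{osc}(f,B)$. Positive constants $c,C$ may change from line to line.

## 2. Lévy chaos

### 2.1. Generator

A *generator* is a stationary, stochastically continuous ID process $X$. For $x=(x_1,\dots,x_p)$ and $u\in\mathbb R^p$, write $\mathbb E e^{i\sum u_jX(x_j)}=e^{\eta(x;u)}$. The associated fields $\omega_{s,t}$ are additive in the interval $[s,t]$, are independent over disjoint intervals, and satisfy
$$
\mathbb E e^{i\sum u_j\omega_{s,t}(x_j)}=\exp\int_s^t\eta(e^rx;u)\,dr. \tag{2}
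$$
Thus $\omega_{s,s+t}$ has the law of $\omega_{0,t}(e^s\cdot)$. We call $\omega_t=\omega_{0,t}$ the weights of $X$. This is the construction of [21] with rate function $g(y)=y$.

### 2.2. Limiting procedure

Put $\phi(q)=d+\ln\mathbb E e^{qX(0)}$. If $\phi(\alpha)=0$, the measures
$$W_t(dx)=e^{\alpha\omega_t(x)+dt}\,dx$$
form a positive martingale. Its limit is the *Lévy multiplicative chaos* with generator $\alpha X$. This definition needs no other hypothesis. For solutions without moments we use the following class.

**Definition 1.** A generator is *regular* if:

- **(R1)** for some $R_0$, the restrictions of $\omega_1$ to two sets at distance greater than $R_0$ are independent;
- **(R2)** $\operatorname{ess\,sup}_{B(0,1)}|\omega_1|$ has all exponential moments, and $\mathbb E\operatorname{osc}(\omega_1,B(0,r))\le Cr^\gamma$ for some $\gamma>0$ and all $r\le1$;
- **(R3)** the law of $X(0)$ is not carried by a set $a+b\mathbb Z$.

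For such a generator $\phi$ is smooth and strictly convex, with $\phi(0)=d$. Let $\alpha$ be its smallest zero in $(0,1]$, when there is one. Then $\phi'(\alpha)\le0$.

**Proposition 2.** *Let $X$ be regular and suppose that $\alpha$ exists. Put $Q_t=W_t$ if $\phi'(\alpha)<0$, and $Q_t=-\alpha\omega_tW_t$ if $\phi'(\alpha)=0$. There is a stationary random measure $Q$, almost surely nonzero, such that $Q_t(f)\to Q(f)$ in probability for every compactly supported $f\in L^1$. It solves (1) with the weights $\alpha\omega_t$.*

The subcritical case is in [21] and the critical Gaussian case is in [12]. We define the *canonical solution* $M^*$ by
$$
\mathbb E[e^{-M^*(f)}\mid Q]=e^{-Q(f^\alpha)},\qquad f\ge0. \tag{3}
$$
It equals $Q$ if $\alpha=1$ and is purely atomic if $\alpha<1$. Replacing $f$ by $fe^{\omega_t}$ in (3) shows that it solves (1) with the weights $\omega_t$.

## 3. Star scale invariant random measures

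### 3.1. Solutions with finite mean

**Theorem 3.** *Let $M$ be a nontrivial $\star$-scale invariant measure with $\mathbb EM(A)<\infty$. Then its weights are those of a generator $X$ with $\phi(1)=0$, and*
$$M\overset{\rm law}{=}YQ,$$
*where $Q$ is the Lévy multiplicative chaos with generator $X$, $\mathbb EQ(A)=1$, and $Y\ge0$ is independent of $Q$. If $M(A)\in L^p$ for some $p\geq1$, then $Y\in L^p$.*

Infinite divisibility of the weights, and their differentiability in law with respect to $t$, are conclusions of the theorem. If $M$ is ergodic, the proof shows that $Y$ is constant.

### 3.2. Solutions without moments

**Theorem 4.** *Consider (1) with the weights of a regular generator.*

1. *There is a nontrivial solution if and only if $\phi$ has a zero in $(0,1]$.*
2. *If $\alpha=1$ or $\phi'(\alpha)=0$, every solution has the law of $YM^*$, with $Y\ge0$ independent of $M^*$.*
3. *If $\alpha<1$ and $\phi'(\alpha)<0$, the same holds for every solution that is short-ranged or satisfies $\mathbb EM(A)^r<\infty$ for all $r\in(0,\alpha)$.*

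The measures $yM^*$ are short-ranged, hence ergodic, and their laws are distinct. So $Y$ is again constant when $M$ is ergodic. Some restriction is necessary in part 3:

**Theorem 5.** *Let $X$ be regular, with $\alpha<1$ and $\phi'(\alpha)<0$. In every dimension, (1) has a mixing solution that is not of the form $YM^*$. If $\phi'(1)<\phi(1)<0$, this solution can be chosen without atoms.*

Regular weights are good in the sense of [21]. For such weights, Conjecture 23 and parts (1), (2) and (4) of Conjecture 24 of [21] are therefore true, while part (3) is false.

## 4. Examples

### 4.1. Lognormal case

A Gaussian generator with a nonzero, compactly supported, Hölder continuous covariance is regular, by the inequalities of Dudley and Borell. This includes all the kernels of [12, Section 2.2].

**Corollary 6.** *For these weights, every nontrivial short-ranged solution is, up to a constant, the standard chaos, the derivative chaos, or the atomic chaos built on one of them, as conjectured in [12].*

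Now take $X=\beta G-\beta^2/2-H$, where $G$ is such a generator, centered and of unit variance. If $0<\beta^2<2d$ and $H>d$, the canonical solution is purely atomic, yet Theorem 5 gives a nontrivial atomless mixing solution.

### 4.2. Other weights

The cone construction of Barral and Mandelbrot [7], as described in [21, Section 4.3], is regular when its ID law is nonlattice and has all exponential moments. Condition (R2) follows from Doob's inequality in the space variable. Theorem 3 also covers weights that are far from regular, with heavy jumps or with no decorrelation along some directions.

## 5. Open problems

We do not describe all solutions when $\alpha<1$ and $\phi'(\alpha)<0$. Appendix C shows that each is conditionally stable with a local index in $[\alpha,1]$. Appendix D suggests that a complete list must involve stationary self-similar random measures. We also leave open how far Definition 1 can be relaxed in Theorem 4.

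## Appendix A. Proof of Theorem 3

We normalize $\mathbb EM(A)=1$ and put $F_t=e^{\omega_t+dt}$. By (1), $\mathbb EF_t(x)=1$. By Scheffé's lemma, $x\mapsto F_t(x)$ is then continuous in $L^1$.

### A.1. Structure of the weights

**Lemma 7.** *The weights are those of a generator, and $\mathbb E|F_t(0)-1|\le C\sqrt t$.*

*Proof.* We first adapt [21, Lemma 25]. Since $F_t>0$, the probability $\mathbb P(M(B(0,r))=0)$ does not depend on $r$. So $M$ charges every ball on the event $\{M\ne0\}$.

Take $r_i>0$ with $\sum r_i<1$, and let $B_i=B(x_i,\delta)$. Given $M^t$, the $M^t$-average of $F_t$ on $B_i$ tends to $F_t(x_i)$ in $L^1$ as $\delta\to0$, uniformly in $M^t$. Hölder's inequality gives
$$
\mathbb E\prod_iF_t(x_i)^{r_i}=\lim_{\delta\to0}\frac{\mathbb E\prod_iM(B_i)^{r_i}}{\mathbb E\prod_i\big(e^{-dt}M(e^tB_i)\big)^{r_i}}.
$$
Hence the law of $M$ determines that of $\omega_t$. Iterating (1) now yields
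$$\omega_{s+t}\overset{\rm law}{=}\omega_s+\omega'_t(e^s\cdot), \tag{4}$$
with independent terms. In particular $\mathbb E\sqrt{F_t(0)}\in(0,1]$ is multiplicative in $t$, so it equals $e^{-at}$ for some $a\ge0$. By Cauchy–Schwarz, $\mathbb E|F_t(0)-1|\le2\sqrt{2at}$.

Put $\chi_t(x)=\mathbb E\sqrt{F_t(0)F_t(x)}$ and $v_n=n(1-\chi_{1/n})$. The function $\sqrt{v_n}$ is subadditive, being a multiple of $\|F_{1/n}(0)^{1/2}-F_{1/n}(x)^{1/2}\|_2$. By (4),
$$\frac1n\sum_{j<n}v_n(e^{j/n}x)\le-\ln\chi_1(x).$$
Averaging this over $B(0,2r)$ bounds the mean of $v_n$ on that ball by $e^d\sup_{B(0,2r)}(-\ln\chi_1)$. Averaging $v_n(x)\le2v_n(y)+2v_n(x-y)$ over $y\in B(0,r)$ then gives
$$\sup_n\sup_{B(0,r)}v_n\le C\sup_{B(0,2r)}(-\ln\chi_1),$$
which tends to $0$ with $r$.

Let $X^n$ be the sum of $n$ independent copies of $\omega_{1/n}$. Each $X^n(x)$ has the law of $\omega_1(0)$, and
$$e^d\,\mathbb E\big(e^{X^n(x)/2}-e^{X^n(0)/2}\big)^2\le2v_n(x).$$
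So the $X^n$ are equicontinuous in probability. Along a subsequence of $n=m!$, their finite-dimensional characteristic functions converge, locally uniformly in $(x,u)$, to those of a stationary, stochastically continuous process $X$. It is ID, as a limit of sums of $n$ i.i.d. terms.

Let $\varphi_t(x;u)$ be the characteristic function of $\omega_t$. We have shown that $n\ln\varphi_{1/n}\to\eta$ locally uniformly. For rational $t$, (4) gives $\varphi_t(x;u)=\prod_{j<nt}\varphi_{1/n}(e^{j/n}x;u)$, and (2) follows by Riemann sums. It extends to all $t$ by (4), since $\omega_t(0)\to0$ in probability as $t\to0$. ∎

### A.2. Setting

This subsection applies to any solution, with or without moments, whose weights come from a generator with $\phi(1)<\infty$.

We call $\xi_k=\omega_{k,k+1}$ the $k$th *slice*. We regard $e^{\xi_k}$ as a random element of $L^1_{\rm loc}$. Its value at $x$ is the upper limit of its averages on the balls $B(x,1/j)$. This is a version, by stationarity and Lebesgue's differentiation theorem.

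By (1) and Kolmogorov's extension theorem, there is a sequence $(\xi_k,M_k)_{k\ge0}$ with
$$M_0=M,\qquad M_k=e^{\xi_k}M_{k+1},\qquad M_k\overset{\rm law}{=}M(e^k\cdot),$$
such that $\mathcal F_n=\sigma(\xi_k:k<n)$ is independent of $\mathcal T_n=\sigma(\xi_k,M_k:k\ge n)$. Put $\mathcal T=\bigcap_n\mathcal T_n$. The law of the sequence is invariant under the translations $\tau_x$ and under the zoom
$$\theta:(\xi_k,M_k)_k\mapsto\big(\xi_{k+1}(\cdot/e),M_{k+1}(\cdot/e)\big)_k .$$

We use the Palm measure $\mathbb Q[F]=\mathbb E\int_AF\circ\tau_x\,M(dx)$, a form of the rooted measure of [16]. A property holds $\mathbb Q$-a.e. if and only if it holds almost surely at $M$-almost every point. For $F\ge0$ and $\mathcal F_n$-measurable $G\ge0$, independence and stationarity give
$$
\mathbb Q[G\cdot F\circ\theta^n]=\mathbb E[Ge^{\omega_n(0)+dn}]\;\mathbb Q[F]. \tag{5}
$$
So if $\phi(1)=0$, then $\theta$ preserves $\mathbb Q$.

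### A.3. Two integrability properties

We return to the case $\mathbb EM(A)=1$, where $\mathbb Q$ is a probability measure. Put $\zeta_k=e^{\xi_k+d}$ and $\zeta=\zeta_0$. Inside an expectation, a field without an argument is evaluated at $0$. We have $W_n=\zeta_0\cdots\zeta_{n-1}\,dx=\mathbb E[M\mid\mathcal F_n]$. Hence $W_n(A)$ is uniformly integrable and $\mathbb EQ(A)=1$.

Fix a strictly positive Schwartz probability density $\kappa$ whose Fourier transform is supported in the unit ball, and let $\kappa_R=R^{-d}\kappa(\cdot/R)$. Put
$$\Phi(u)=\sqrt{1+u^2}-1,\qquad \ell(R)=\mathbb E\,\Phi(\zeta*\kappa_R-1).$$
The function $\Phi$ is convex and $1$-Lipschitz, and $\Phi(2u)\le4\Phi(u)$.

**Lemma 8.** *We have $\mathbb E[\zeta\ln\zeta]\le d$ and $\sum_k\ell(e^{k/2})<\infty$.*

*Proof.* Let $\zeta_k^\rho$ be the convolution of $\zeta_k$ with the probability density proportional to $\exp(-e^k|x|/\rho)$, and let $\Pi_n=\prod_{k<n}\zeta^\rho_k$. Translating the slices by independent random vectors preserves their joint law. So $\int_A\Pi_n$ is a conditional expectation of a copy of $W_n(A)$, and is uniformly integrable.

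Since $\ln\Pi_n$ is $(e^n/\rho)$-Lipschitz, we have $\Pi_n\le C_\rho e^{dn}\int_A\Pi_n$ on $A$. Under the probability $\mathbf 1_A(x)\Pi_n(x)\,dx\,d\mathbb P$, the last integral is tight, and $\ln\Pi_n(x)$ is a sum of $n$ i.i.d. terms with mean $\mathbb E[\zeta_0^\rho\ln\zeta_0^\rho]$. This mean is therefore at most $d$. Let $\rho\to0$ and apply Fatou's lemma.

For the second claim we use the argument of Wiener's lemma. Take a real Schwartz function $\tilde\kappa$ whose Fourier transform equals $1$ on the unit ball. There is $R_1$ such that $\|\tilde\kappa_R*(\delta_0-\lambda)\|_1\le1/2$ for all $R\ge R_1$ and all probability measures $\lambda$ on $-A$. Then
$$\lambda'=\kappa_R*\sum_{j\ge0}\big(\tilde\kappa_R*(\delta_0-\lambda)\big)^{*j}$$
satisfies $\|\lambda'\|_1\le2$ and $\lambda*\lambda'=\kappa_R$.

The ratio $g_k=W_{k+1}(A)/W_k(A)$ equals $\zeta_k*\lambda(0)$ for an $\mathcal F_k$-measurable $\lambda$ of this kind. Jensen's inequality and stationarity give
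$$
\ell^*_k:=\sup_{R\ge R_1}\ell(e^kR)\le4\,\mathbb E[\Phi(g_k-1)\mid\mathcal F_k]\le C\,\mathbb E[(\sqrt{g_k}-1)^2\mid\mathcal F_k].
$$
Since $\mathbb E[g_k\mid\mathcal F_k]=1$, this reads $\mathbb E[\sqrt{g_k}\mid\mathcal F_k]\le1-c\ell_k^*$. Thus $\mathbb E\sqrt{W_n(A)}\le\prod_{k<n}(1-c\ell_k^*)$. The left side does not tend to $0$, so $\sum\ell_k^*<\infty$, which implies the claim. ∎

### A.4. The difference of two typical points

The continuity of the scale parameter enters through two bounds, valid for $0<s\le1$ and real $a\neq0$:
$$
\mathbb E\big|e^{\omega_{s,1+s}+d}-\zeta\big|\le C\sqrt s,\qquad\Big|\int_0^s\exp(iae^r)\,dr\Big|\le\frac2{|a|}. \tag{6}
$$
The first follows from Lemma 7 and the second from an integration by parts. Note that $e^{\omega_{s,1+s}+d}$ has the law of $\zeta(e^s\cdot)$.

For an integer $L\geq 1$, write
$$c_L(y)=\mathbb E[(\zeta(0)\wedge L)(\zeta(y)\wedge L)]=\int e^{iu\cdot y}\sigma^L(du).$$
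By the first bound in (6), $|c_L(e^sy)-c_L(y)|\le CL\sqrt s$ for all $y$. By the second, the average of $c_L(e^{k+r}y)$ over $r\in[0,s]$ tends to $\sigma^L(y^\perp)$ as $k\to\infty$. Therefore
$$c_L(e^ky)\to\sigma^L(y^\perp). \tag{7}$$

Call a Borel set $E\subset\mathbb R^d$ *negligible* if $M\otimes M\{(x,x'):x'-x\in E\}=0$ almost surely. These are the null sets of the finite measure
$$\pi(E)=\sum_{j\ge1}2^{-j}\,\mathbb Q\Big[\frac{M(E\cap B(0,j))}{1+M(B(0,j))}\Big].$$
Call a sequence of Borel sets $(E_k)$ *thin* if there is $\delta>0$ such that, for every $R$, the set $E_k\cap B(0,R)$ is covered by $O(e^{(d-\delta)k})$ balls of radius $e^{-k}$.

**Proposition 9.** *If $(E_k)$ is thin, then $\limsup E_k$ is negligible.*

*Proof.* Let $V$ be a linear subspace of minimal dimension with $\pi(V)>0$. Let $\bar\zeta$ and $\bar\zeta^L$ be the conditional expectations of $\zeta(0)$ and $\zeta(0)\wedge L$ given the events of $\sigma(\zeta)$ that are invariant under translations by $V$. Then $\sigma^L(V^\perp)=\mathbb E(\bar\zeta^L)^2$.

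For $u\notin V^\perp$, the subspace $V\cap u^\perp$ is negligible by minimality. By Fubini's theorem, $\sigma^L(y^\perp\setminus V^\perp)=0$ for $\pi$-a.e. $y\in V$. So (7) gives
$$c_L(e^ky)\to\mathbb E(\bar\zeta^L)^2\qquad\text{for $\pi$-a.e. }y\in V. \tag{8}$$

*Step 1: $\bar\zeta=1$.* Let $\mu$ be the restriction of $M$ to $V\cap B(0,R)$, with $R$ so large that $\mathbb Q(\mu\ne0)>0$. Let $\mathbb Q'$ be $\mathbb Q$ conditioned on $\mu\ne0$. Put $\mu_k=\mu/\zeta_k$, and let $\lambda,\lambda_k$ be the normalizations of $\mu,\mu_k$.

By (5), under $\mathbb Q'$ the rescaled slices are i.i.d. and $\zeta_k$ is independent of $\mu_k$. Under $\mathbb Q_k=\zeta_k(0)^{-1}\mathbb Q'$ this independence persists, and $\zeta_k$ has its original law. The law of the density does not depend on $k$, so $(\mathbb Q_k)$ and $\mathbb Q'$ are mutually contiguous.

We claim that
$$|\mu|/|\mu_k|-\bar\zeta\circ\theta^k\to0\quad\text{in probability}. \tag{9}$$
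Here $|\mu|/|\mu_k|=\lambda_k(\zeta_k)$. Under $\mathbb Q_k$, truncating both terms at level $L$ costs at most $2\mathbb E(\zeta-L)^+$ in mean. Given $\lambda_k$, the second moment of $\lambda_k(\zeta_k\wedge L)-\bar\zeta^L\circ\theta^k$ is
$$\iint\big(c_L(e^k(y-y'))-\mathbb E(\bar\zeta^L)^2\big)\,\lambda_k(dy)\lambda_k(dy').$$
By (8), the bounded integrand tends to $0$ for $\lambda\otimes\lambda$-a.e. pair. Moreover $\lambda_k\le\varepsilon^{-1}\lambda_k(\zeta_k)\lambda$ on $\{\zeta_k\ge\varepsilon\}$. Under $\mathbb Q_k$, the variable $\lambda_k(\zeta_k)$ has mean $1$, and $\lambda_k\{\zeta_k<\varepsilon\}$ has mean $\mathbb P(\zeta<\varepsilon)$. Hence the double integral tends to $0$ in probability, which proves (9).

Let $\chi,\chi_k,\gamma$ be the characteristic functions of $\ln|\mu|$, $\ln|\mu_k|$, $\ln\bar\zeta$ under $\mathbb Q'$. By (9) and independence, $\chi=\chi_k\gamma+o(1)$. A bounded i.i.d. sequence converges weakly in $L^2$ to its mean, so (9) also gives $\chi_k=\chi\bar\gamma+o(1)$. Thus $|\gamma|=1$ near $0$. So $\bar\zeta$ is constant, and it equals its mean $1$.

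*Step 2: $V\cap\limsup E_k$ is negligible.* Take $0<\varepsilon<\delta/5$. By Lemma 8, choose $L$ with $\mathbb E[\zeta\ln^+(\zeta/L)]<\varepsilon$. Almost surely, for $M$-a.e. $x$ and all large $k$,
$$
\prod_{j<k}\zeta_j(x)\le e^{\varepsilon k}\prod_{j<k}(\zeta_j(x)\wedge L),\qquad M_k(B(x,e^{-k}))\le e^{\varepsilon k}. \tag{10}
$$
The first bound is the law of large numbers under $\mathbb Q$. For the second, put $U=\ln M(B(0,1))$. Since $B(y,1/e)\subset B(x,1)$ when $|x-y|<1/e$, Fubini's theorem gives
$$\mathbb Q[e^{U\circ\theta-U}]=\mathbb E\int_A\frac{M_1(B(x,1/e))}{M(B(x,1))}M(dx)\le\mathbb EM_1([-1,2]^d)<\infty .$$
By Birkhoff's theorem, $U\circ\theta^k/k$ converges $\mathbb Q$-a.s. in $[-\infty,\infty)$. The limit is $0$ because $U\circ\theta^k$ is stationary.

By Step 1, $\bar\zeta^L\le1$. So (8) shows that, for $\pi$-a.e. $y\in V$ and all large $k$,
$$\prod_{j<k}c_L(e^jy)\le e^{\varepsilon k}. \tag{11}$$
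Consider the pairs $(x,x')$ in a fixed bounded set such that both points satisfy (10), and $x'-x$ lies in $E_k$ and satisfies (11). Write $M=e^{-dk}\zeta_0\cdots\zeta_{k-1}M_k$ and condition on $M_k$. The expected $M\otimes M$-mass of these pairs is at most
$$Ce^{3\varepsilon k}e^{-2dk}\cdot e^{(d+\varepsilon)k}\cdot e^{(d-\delta+\varepsilon)k}=Ce^{(5\varepsilon-\delta)k}.$$
The Borel–Cantelli lemma completes Step 2.

If $V\ne\mathbb R^d$, the constant sequence $E_k=V$ is thin, and Step 2 contradicts $\pi(V)>0$. Hence $V=\mathbb R^d$. ∎

### A.5. $M$ is a Lévy multiplicative chaos

We first replace the slices by nearby fields whose correlations are summable outside a thin sequence.

**Lemma 10.** *On an extension of the probability space there are fields $a_k\ge0$, $k\ge1$, each a function of $\zeta_k$ and of its own independent randomness, a thin sequence $(E_k)$, and a summable sequence $(\gamma_k)$, such that*
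$$\mathbb E|a_k(x)-\zeta_k(x)|\le\gamma_k,\qquad\mathbb E[a_k(x)a_k(x+y)]\le1+\gamma_k\quad(y\notin E_k).$$

*Proof.* Let $R=e^{k/2}$ and $K=2/\inf_{B(0,2)}\kappa$. Put
$$b_k(x)=\zeta(x)\,\mathbf 1\{\zeta(x)\le e^{k/8}\}\,\mathbf 1\Big\{\int_{B(x,R)}\zeta\le KR^d\Big\}.$$
We have $\int_{B(0,2R)}\zeta\le\frac12KR^d\,\zeta*\kappa_R(0)$. Averaging over $x\in B(0,R)$ therefore gives
$$\mathbb E(\zeta-b_k)\le\mathbb E[\zeta;\zeta>e^{k/8}]+C\,\mathbb E[\zeta*\kappa_R;\ \zeta*\kappa_R>2].$$
The last term is at most $C\ell(R)$, so both terms are summable by Lemma 8.

The integral of $b_k$ on any ball of radius $R/2$ is at most $KR^d$, so $b_k*\kappa_R\le C$. Consequently
$$\mathbb E(b_k*\kappa_R-1)^2\le C\,\mathbb E\Phi(b_k*\kappa_R-1)\le C\ell(R)+C\,\mathbb E(\zeta-b_k).$$
Write $\mathbb E[(b_k(0)-1)(b_k(y)-1)]=\int e^{iu\cdot y}\sigma_k(du)$. Choose $c_0>0$ with $|\hat\kappa|\ge1/2$ on $\{|u|\le c_0\}$. Then
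$$|\sigma_k|\le1+e^{k/8},\qquad\sum_k\sigma_k\{|u|\le c_0e^{-k/2}\}<\infty .$$

Let $s_k$ be uniform on $[0,k^{-4}]$. By (6), we can couple $\zeta_k$ with a copy $a_k$ of $b_k(e^{k+s_k}\cdot)$ so that $\mathbb E|a_k(x)-\zeta_k(x)|\le Ck^{-2}+\mathbb E(\zeta-b_k)$. Define
$$E_k=\big\{y:\ \sigma_k\{u\ne0:|u\cdot y|\le e^{-k/4}|u|\}>k^{-2}\big\}.$$
By Fubini's theorem and Markov's inequality, the $e^{-k}$-neighborhood of $E_k$ has volume $O(k^2e^{-k/8})$ in any fixed ball. So $(E_k)$ is thin.

Let $y\notin E_k$. Outside the low frequencies and a set of $\sigma_k$-mass at most $k^{-2}$, we have $e^k|u\cdot y|\ge c_0e^{k/4}$. Since $\mathbb Eb_k\le1$, the second bound in (6) gives
$$\mathbb E[a_k(x)a_k(x+y)]\le1+\sigma_k\{|u|\le c_0e^{-k/2}\}+k^{-2}+Ck^4e^{-k/8}.\qquad∎$$

*End of the proof of Theorem 3.* Fix a box $B$. The reverse martingale $e^{-dn}M_n(B)=\mathbb E[M(B)\mid\mathcal T_n]$ converges in $L^1$. By the mean ergodic theorem for $M$, its limit is $Y\operatorname{vol}(B)$, where $Y=\mathbb E[M(A)\mid\mathcal T]$. This variable is independent of the slices, and it lies in $L^p$ if $M(A)$ does. By density, $e^{-dn}M_n(f)\to Y\int f$ in $L^1$ for all $f\in L^1$. Hence, in $L^1$,
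$$
N_{s,n}:=\mathbb E[M(B)\mid\mathcal F_s\vee\mathcal T_n]\xrightarrow[n\to\infty]{}YW_s(B)\xrightarrow[s\to\infty]{}N:=YQ(B),
$$
and $N=\mathbb E[M(B)\mid\mathcal F_\infty\vee\mathcal T]$.

The measures $\widetilde M_s=\prod_{k\ge s}\min(1,a_k/\zeta_k)\cdot M$ increase to $M$, because $\mathbb E(M-\widetilde M_s)(B)\le\operatorname{vol}(B)\sum_{k\ge s}\gamma_k$. By Proposition 9,
$$I_s:=\widetilde M_s\otimes\widetilde M_s\Big\{(x,x')\in B^2:\ x'-x\notin\bigcup_{k\ge s}E_k\Big\}\uparrow M(B)^2 .$$
For $n>s$ we have $\widetilde M_s\le e^{-dn}\prod_{k<s}\zeta_k\prod_{s\le k<n}a_k\cdot M_n$. So Lemma 10 gives
$$\mathbb E[I_s\mid\mathcal F_s\vee\mathcal T_n]\le N_{s,n}^2\prod_{k\ge s}(1+\gamma_k).$$
Divide by $(1+N_{s,n})^2$, take expectations, and let $n$ and then $s$ tend to infinity. Fatou's lemma yields
$$\mathbb E\frac{M(B)^2}{(1+N)^2}\le\mathbb E\frac{N^2}{(1+N)^2}.$$
Since $\mathbb E[M(B)\mid N]=N$, this says that $\mathbb E[(M(B)-N)^2/(1+N)^2]\le0$. Thus $M(B)=YQ(B)$ almost surely, for every box $B$. ∎

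## Appendix B. Proof of Proposition 2

From now on the generator is regular. The tools of this appendix are the truncated second moment method (see [8]) and the truncated derivative martingale of [10, 12].

### B.1. Moment estimates

Fix $r\in[0,1]$. Put $S_t=r\omega_t-t\phi(r)$ and $\bar S_n=\max(S_0,\dots,S_n)$. Let $\widehat{\mathbb P}$ have density $e^{S_t(0)+dt}$ on the weights up to time $t$. Under $\widehat{\mathbb P}$, the sequence $\omega_n(0)$ is a random walk with drift $\phi'(r)$, and $S_n(0)$ has drift $r\phi'(r)-\phi(r)$.

For fixed $R\ge2\sqrt d$, let $\Delta_n(x)=\sum_{k<n}\operatorname{osc}(\xi_k,B(x,Re^{-n}))$. If $O$ is the $k$th term, then (R2), the bound $e^{pO}\le1+pOe^{pO}$ and Cauchy–Schwarz give $\widehat{\mathbb E}e^{pO}\le1+C_pe^{\gamma(k-n)/2}$. Hence, for all $p>0$,
$$
\sup_n\widehat{\mathbb E}e^{p\Delta_n}<\infty,\qquad\mathbb E\sup_{B(0,Re^{-n})}e^{r\omega_n}\le Ce^{n(\phi(r)-d)}. \tag{12}
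$$

When the drift of $S$ is zero, we use the following classical bounds for centered walks with finite positive variance (see [2, Section 2]). For $u,b\ge0$,
$$
\frac c{\sqrt{1+n}}\le\widehat{\mathbb P}(\bar S_n\le u)\le\frac{C(1+u)}{\sqrt{1+n}},\qquad
\widehat{\mathbb P}(\bar S_n\le u,\ S_n\ge u-b)\le\frac{C(1+u)(1+b)^2}{(1+n)^{3/2}}. \tag{13}
$$

Let $G(x)\ge0$ be a function of $(S_0(x),\dots,S_n(x))$, and put $w=e^{S_n+dn}G$. Suppose that $j=n$, or that $j<n$ and $|x-y|>R_0e^{-j}$. By (R1) and Cauchy–Schwarz,
$$
\mathbb E[w(x)w(y)]\le\mathbb E\big[\mathbb E(w\mid\mathcal F_j)^2\big]=e^{dj}\,\widehat{\mathbb E}\big[e^{S_j}\widehat{\mathbb E}(G\mid\mathcal F_j)^2\big]. \tag{14}
$$

Let $\nu$ be a nontrivial stationary random measure whose masses on unit balls are bounded by a constant. Let $\nu_n$ be a copy of $\nu(e^n\cdot)$ independent of $\mathcal F_n$. The pairs in $A^2$ whose smallest admissible index in (14) is $j$ have $\nu_n\otimes\nu_n$-mass at most $Ce^{2dn-dj}$. Therefore
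$$
\mathbb E\Big(\int_Ae^{S_n}G\,d\nu_n\Big)^2\le C\sum_{j\le n}\widehat{\mathbb E}\big[e^{S_j}\widehat{\mathbb E}(G\mid\mathcal F_j)^2\big]. \tag{15}
$$

**Lemma 11.** *Suppose $r\phi'(r)\le\phi(r)$. Put $p_n=\widehat{\mathbb P}(\bar S_n\le0)$ and $Z_n=\int_Ae^{S_n}\mathbf 1\{\bar S_n\le0\}\,d\nu_n$. Then*
$$\mathbb EZ_n=p_n\mathbb E\nu(A),\qquad\mathbb EZ_n^2\le Cp_n^2,\qquad\sum_np_n=\infty .$$
*If $r\phi'(r)<\phi(r)$, then $\inf_np_n>0$.*

*Proof.* The mean follows from the definition of $\widehat{\mathbb P}$. If the drift is negative, then $\inf p_n>0$. The $j$th term of (15) is then at most $\widehat{\mathbb E}e^{\lambda S_j}$ for any $\lambda\in(0,1)$, which decays geometrically for small $\lambda$. If the drift is zero, (13) bounds the sum in (15) by
$$C\sum_{j\le n}(1+j)^{-3/2}(1+n-j)^{-1}\le C(1+n)^{-1}\le Cp_n^2.\qquad∎$$

### B.2. Construction of $Q$

Take $r=\alpha$, so that $S_t=\alpha\omega_t$. If $\phi'(\alpha)<0$, apply Lemma 11 to Lebesgue measure. The Paley–Zygmund inequality gives $\mathbb P(W_n(A)\ge c)\ge c$, so the martingale limit $Q$ is nontrivial.

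Suppose $\phi'(\alpha)=0$. We first show that $\sup_n\sup_AS_n<\infty$ almost surely. Cover $A$ by $Ce^{dn}$ balls of radius $e^{-n}$. If a point of one ball first exceeds $v\geq0$ at time $n$, then $S_n>v-\Delta_n$ and $\bar S_{n-1}\le v+\Delta_n$ at its center. Changing measure and using Hölder's inequality, we bound the probability that this happens in some ball by
$$
Ce^{-v}\sum_{j\ge1}e^j\,\widehat{\mathbb P}(\Delta_n\ge j-1)^{1/4}\,\widehat{\mathbb P}(S_n>v-j,\ \bar S_{n-1}\le v+j)^{3/4}.
$$
Condition on the last step of the walk and apply (12) and (13). The bound is at most $C(1+v)e^{-v}n^{-9/8}$. Sum over $n$ and let $v\to\infty$.

For $u\ge0$, let $\Lambda(u)$ be the $\widehat{\mathbb P}$-mean of $S_n$ at the first $n$ with $S_n>u$. Put $\Lambda(u)=0$ for $u<0$. This function is nondecreasing, and $\Lambda(u)=\widehat{\mathbb E}\Lambda(u-S_1)$ for $u\ge0$. Also $|\Lambda(u)-u^+|\le C$, since the mean overshoot is bounded when the ladder heights have a second moment [18].

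The measures
$$D_n^v=\Lambda(v-S_n)\mathbf 1\{\bar S_n\le v\}W_n$$
form a martingale, which is locally bounded in $L^2$ by (13) and (15). Its limit $D^v$ is nontrivial and nondecreasing in $v$.

For $n\le t\le n+1$, the conditional expectation of $D^v$ given $(\omega_s)_{s\le t}$ has density $((v-S_t)^++O(1))\mathbf 1\{\bar S_n\le v\}$ with respect to $W_t$. Tested against $f$, it differs from $-S_t\mathbf 1\{\bar S_n\le v\}W_t$ by at most $C(1+v)\|f\|_1\widehat{\mathbb P}(\bar S_n\le v)$ in mean. This tends to $0$. So, on the event that every $S_n$ is at most $v$ on the support of $f$, we have $Q_t(f)\to D^v(f)$ and $W_t(f)\to0$ in probability. We put $Q=\lim_{v}D^v$.

In both cases, split $\omega_{t+s}=\omega_t+\omega_{t,t+s}$, condition on $\omega_t$, and let $s\to\infty$. In the critical case the extra term vanishes because $W_s(f)\to0$. We obtain $Q=e^{\alpha\omega_t}Q^t$, where $Q^t$ is built from $\omega_{t,\cdot}$ and has the law of $Q(e^t\cdot)$. This is (1). It also shows that $\{Q=0\}$ is a tail event of the slices, so $Q\ne0$ almost surely. ∎

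## Appendix C. Proof of Theorem 4

### C.1. The equation with weights $\alpha\omega_t$

**Proposition 12.** *Every solution $N$ of (1) with the weights $\alpha\omega_t$ has the law of $YQ$, with $Y\geq0$ independent of $Q$.*

*Proof.* Construct $(N_k)$ as in A.2, and build $Q^k$ from the same slices. The measures $N'_k=N_k+Q^k$ satisfy the same relations. Let $\mathbb Q$ be the Palm measure of $N'=N+Q$. By (5) it is $\theta$-invariant. It is $\sigma$-finite, being finite on each set $\{N'(B(0,2))\le K\}$.

*The zoom is conservative.* Otherwise there is a set $E$ with $\mathbb Q(E)>0$ whose preimages $\theta^{-n}E$ are disjoint. We may assume that $N'(B(0,2))\le K$ on $E$. Apply Lemma 11, with $r=\alpha$, to the measures $\nu_n(dx)=\mathbf 1_E\circ\theta^n\circ\tau_x\,N_n'(dx)$. By disjointness, $N'(A)\ge\sum_nZ_n$. By Minkowski's inequality,
$$\Big\|\sum_{n\le m}Z_n\Big\|_2\le C\,\mathbb E\sum_{n\le m}Z_n,$$
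and this mean tends to infinity. The Paley–Zygmund inequality gives $\mathbb P(N'(A)=\infty)>0$, which is impossible.

Now adjoin independent slices $\xi_k$, $k<0$, with their laws tilted by $e^{\alpha\xi_k(0)+d}$. By (5), $\theta$ extends to a measure-preserving map of the product space. A measure-preserving map of a $\sigma$-finite space is conservative if and only if $\sum_nF\circ\theta^n=\infty$ a.e. for some integrable $F>0$ [1, Section 1.1]. So the extension is conservative too. Almost every point of a measurable set therefore returns to it infinitely often.

*The density is constant.* Let $g=dN/dN'$, which is also $dN_n/dN_n'$ for every $n$. Put $B_n=B(0,Re^{-n})$ and
$$
O=\inf_{a\in[0,1]}\frac1{N'(B_0)}\int_{B_0}|g-a|\,dN',\qquad\Delta=\sum_{k<0}\operatorname{osc}(\xi_k,B_0).
$$
By (12), $\Delta<\infty$ a.e. Since $N'_n=e^{-\alpha\omega_n}N'$,
$$
O\circ\theta^n\le e^{\Delta\circ\theta^n}\frac1{N'(B_n)}\int_{B_n}|g-g(0)|\,dN'.
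$$
The last average tends to $0$ a.e., by the differentiation theorem for Radon measures. So each set $\{O>\varepsilon,\ \Delta<K\}$ is visited only finitely often, and by recurrence it is null.

Thus $O=0$ a.e. for every $R$, which means that $N=a(N+Q)$ for a random constant $a$. Since $Q\ne0$, we get $N=YQ$. Finally $N_n=YQ^n$ for every $n$, so $Y$ is independent of the slices. ∎

### C.2. Every solution is conditionally stable

Let $M$ be any solution, in the setting of A.2, and put $\mathcal G=\mathcal F_\infty\vee\mathcal T$. Conditioning a Laplace transform on the weights is the disintegration method of the discrete theory [4, 5, 19]. Here we must also condition on $\mathcal T$, and a resampling argument takes the place of the Choquet–Deny theorem.

**Proposition 13.** *There are a $\mathcal G$-measurable random measure $\Psi$ and a $\mathcal G$-measurable function $q$ with values in $(0,1]$ such that*
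$$\mathbb E[e^{-M(f)}\mid\mathcal G]=\exp\Big(-\int f(x)^{q(x)}\Psi(dx)\Big).$$
*The pair $(q,\Psi)$ is stationary. Moreover $\Psi=e^{q\omega_n}\Psi_n$, where $(q,\Psi_n)$ is $\mathcal T_n$-measurable and has the law of $(q(e^n\cdot),\Psi(e^n\cdot))$.*

*Proof.* Consider finitely many disjoint compact sets. By (R1), the restrictions of $M$ to them are independent given $\mathcal F_s\vee\mathcal T_n$, for $s$ large and $n\ge s$. Since $\mathcal F_s$ is independent of $\mathcal T_s$, these $\sigma$-fields decrease to $\mathcal F_s\vee\mathcal T$ up to null sets. Letting $s\to\infty$, we get independence given $\mathcal G$. Using finite unions of rational boxes and inner regularity, we conclude that the conditional law of $M$ almost surely has independent increments.

Such a measure is the independent sum of a deterministic measure, independent masses at fixed points, and a Poisson sum of atoms [17]. Hence
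$$-\ln\mathbb E[e^{-M(f)}\mid\mathcal G]=\int g_x(f(x))\,\Psi(dx),$$
where $g_x$ vanishes at $0+$ and belongs to the set $\mathcal K$ of positive, concave, nondecreasing functions on $(0,\infty)$ with $g(1)=1$. We define $g_x(\lambda)$ by differentiation of measures, which makes it measurable and compatible with translations. Since $\mathcal F_n$ is independent of $\mathcal T_n$, the corresponding pair for $M_n$ is the rescaling of $(g,\Psi)\circ\theta^n$. It remains to prove that $g_x$ is a power function.

Elements of $\mathcal K$ lie between $\lambda\wedge1$ and $\lambda\vee1$, and $\mathcal K$ is compact for the norm $\|g\|=\int_0^\infty e^{-\lambda}|g|\,d\lambda$. The maps $T_bg=g(e^b\cdot)/g(e^b)$ define a continuous action of $\mathbb R$. Its set of fixed points is $\mathcal P=\{\lambda^q:0\le q\le1\}$.

Replace $\xi_k$ by an independent copy $\xi_k'$, recompute $M_0,\dots,M_k$, and mark the resulting objects with a prime. This preserves the law, and does not change $\mathcal F_k\vee\mathcal T$-measurable variables. By approximation, for every $\mathcal G$-measurable variable $F$,
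$$F'\to F\quad\text{in probability as }k\to\infty. \tag{16}$$
On $A$, the function $x\mapsto g_x$ is the limit in $L^1(\Psi)$ of its $\Psi$-averages on dyadic cubes. The error has the same law for the primed objects. Applying (16) to these averages, we obtain
$$\int_A\|g_x-g'_x\|\,(\Psi\wedge\Psi')(dx)\to0\quad\text{in probability}. \tag{17}$$

Let $(g^\circ,\Psi^\circ)$ be the pair associated with $e^{-\xi_k}M$. It is independent of $(\xi_k,\xi_k')$. We have $g=T_{\xi_k}g^\circ$ and $\Psi=g^\circ(e^{\xi_k})\Psi^\circ$, and likewise with primes. By Jensen's inequality, $\Psi^\circ(A)/\Psi(A)$ is at most the $\Psi^\circ$-average of $e^{|\xi_k|}$ on $A$. So $\Psi^\circ(A)$ is tight in $k$.

With $\xi,\xi'$ independent copies of $X(0)$, define two continuous functions on $\mathcal K$:
$$
G_1(g)=\mathbb E\big[\|T_\xi g-T_{\xi'}g\|\min(1,e^\xi,e^{\xi'})\big],\qquad G_2(g)=\mathbb E\big[\operatorname{dist}(T_\xi g,\mathcal P)(1+e^\xi)\big].
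$$
We have $\Psi\wedge\Psi'\ge\min(1,e^{\xi_k},e^{\xi'_k})\Psi^\circ$. So (17), tightness and bounded convergence give $\int_AG_1(g^\circ)\,d\Psi^\circ\to0$ in probability.

If $G_1(g)=0$, the stabilizer of $g$ is a closed subgroup containing $\xi-\xi'$ almost surely. By (R3) it is $\mathbb R$, so $G_2(g)=0$. By compactness, $G_2\le\varepsilon+C_\varepsilon G_1$ for every $\varepsilon>0$. Hence $\int_AG_2(g^\circ)\,d\Psi^\circ\to0$ in probability. This integral bounds the conditional mean of $\int_A\operatorname{dist}(g,\mathcal P)\,d\Psi$ given $(g^\circ,\Psi^\circ)$. The latter variable does not depend on $k$, so it is zero. ∎

### C.3. Identification of the index

**Lemma 14.** *We have $q\ge\alpha$, $\Psi$-a.e. If $\phi>0$ on $(0,1]$, then $\Psi=0$.*

*Proof.* Otherwise there is $q_0\in(0,1]$, with $\phi>0$ on $[0,q_0]$, such that $\Psi$ charges $\{|q-q_0|<\varepsilon\}$ with positive probability for every $\varepsilon>0$. Let $r$ minimize $\phi$ on $[0,q_0]$. Then $r\phi'(r)\le0<\phi(r)$ and $(q_0-r)\phi'(r)\ge0$.

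Let $\nu$ be the restriction of $\Psi$ to the points $x$ with $|q(x)-q_0|<\varepsilon$ and $\Psi(B(x,2))\le K$. It is nontrivial for large $K$. Let $\nu_n$ be the corresponding part of $\Psi_n$. Lemma 11 gives $\mathbb P(Z_n\ge c)\ge c$.

By the law of large numbers, the contribution to $Z_n$ of the points with $|\omega_n/n-\phi'(r)|>\varepsilon$ tends to $0$ in mean. At the other points,
$$q\omega_n-S_n=(q-r)\omega_n+n\phi(r)\ge n\phi(r)/2$$
if $\varepsilon$ is small. So $\Psi(A)\ge ce^{n\phi(r)/2}$ with probability bounded away from $0$, which is impossible. ∎

**Lemma 15.** *Suppose that, for every $v>\phi'(\alpha)$,*
$$M\{x\in A:\omega_n(x)>vn\}\to0\quad\text{in probability}. \tag{18}$$
*Then $q\le\alpha$, $\Psi$-a.e.*

*Proof.* The sets in (18) are $\mathcal G$-measurable, so their $\Psi$-mass also tends to $0$ in probability. Let $\mu$ be the restriction of $\Psi$ to $A\cap\{q>\alpha\}$. In the notation of the resampling above, $\mu=e^{q\xi_k}\mu^\circ$ and $\mu'=e^{q\xi'_k}\mu^\circ$. Since $\mathbb E[(\xi-\phi'(q))e^{q\xi}]=0$ for each fixed $q$, independence gives
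$$\mathbb E\Big[\frac1{1+|\mu'|}\int(\xi_k-\phi'(q))\,d\mu\Big]=0 .$$
Let $\langle\cdot\rangle$ denote the $\mu^\circ$-average. By Jensen's inequality,
$$\frac1{1+|\mu'|}\int(1+\xi_k^2)\,d\mu\le\langle e^{|\xi'_k|}\rangle\,\langle(1+\xi_k^2)e^{|\xi_k|}\rangle,$$
which is bounded in $L^2$. The same holds without the primes. So, by (16), replacing $|\mu'|$ by $|\mu|$ changes the expectation above by $o(1)$.

Consider the finite measure $\mathbf m=(1+|\mu|)^{-1}\mu(dx)\,d\mathbb P$. We have shown that $(\xi_k)$ is bounded in $L^2(\mathbf m)$ and that $\mathbf m(\xi_k)\to\mathbf m(\phi'(q))$. Both statements then hold for the averages $\omega_n/n$. Since $\mathbf m\{\omega_n>vn\}\to0$ for every $v>\phi'(\alpha)$, it follows that $\mathbf m(\phi'(q)-\phi'(\alpha))\le0$. By strict convexity of $\phi$, $\mathbf m=0$. ∎

### C.4. End of the proof

Part 1 follows from Proposition 2 and Lemma 14.

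For parts 2 and 3 it suffices to show that $q=\alpha$. Indeed, $\Psi$ then solves (1) with the weights $\alpha\omega_t$ at integer times, which is all that the proof of Proposition 12 uses. So $\Psi$ has the law of $YQ$, and $M$ has the law of $Y^{1/\alpha}M^*$. When $\alpha=1$, Lemma 14 already gives $q=\alpha$. In the other cases we verify (18).

*The critical case.* If $\phi'(\alpha)=0$ and $v>0$, then (12) gives $\mathbb P(\sup_A\omega_n>vn)\le Ce^{-\alpha vn}$.

*Moments of all orders below $\alpha$.* Take $0<r<\alpha<r'\le1$ and cover $A$ by cubes of side $e^{-n}$. Subadditivity of $u\mapsto u^r$ and (12) give
$$\mathbb E\big[M\{x\in A:\omega_n(x)>vn\}^r\big]\le C\,\mathbb E[M(A)^r]\;e^{n(\phi(r')-(r'-r)v)}.$$
Since $v>\phi'(\alpha)$, we can choose $r'$ with $\phi(r')<(r'-\alpha)v$. The exponent is then negative for $r$ close to $\alpha$.

*Short-ranged solutions.* We show that these have the moments just used. Put $w=-\phi'(\alpha)>0$ and fix $\varepsilon\in(0,w)$. Among the cubes $e^{-n}(j+A)$, $j\in\mathbb Z^d$, that meet $A$, call a cube typical if $|\omega_n+wn|\le\varepsilon n$ throughout it.

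By (12) and the law of large numbers, the expected $W_n$-mass of the other cubes tends to $0$. A typical cube has $W_n$-mass at most $e^{-\alpha(w-\varepsilon)n}$. Since $\mathbb P(W_n(A)\ge c)\ge c$, there are at least $ce^{\alpha(w-\varepsilon)n}$ typical cubes with probability bounded below. Given $\mathcal F_n$, a fixed proportion of them are far enough apart for their $M_n$-masses to be independent copies of $M(A)$. Therefore
$$\mathbb P\big(M(A)>e^{(w+2\varepsilon)n}\big)\le e^{-\alpha(w-\varepsilon)n}$$
for all large $n$. Otherwise $M([0,2]^d)\ge e^{\varepsilon n}$ with probability bounded below along a subsequence. So $M(A)$ has moments of all positive orders below $\alpha(w-\varepsilon)/(w+2\varepsilon)$, and $\varepsilon$ is arbitrary. ∎

## Appendix D. Proof of Theorem 5

The idea is to let the chaos act on a singular self-similar measure instead of Lebesgue measure.

Choose $q\in(\alpha,1]$ with $q\phi'(q)<\phi(q)<0$. Any $q$ close to $\alpha$ will do, and we take $q=1$ if $\phi'(1)<\phi(1)<0$. Choose $h\in(0,1/2)$ with $q\phi'(q)-\phi(q)<-2h$. Put
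$$H=d-\phi(q)>d,\qquad\beta=\frac h{H-d+h}\in(0,1).$$

*A self-similar measure.* We use a positive, $d$-dimensional version of the local time stable motion of Cohen and Samorodnitsky [11]. Let $\mathsf B$ be the continuous centered Gaussian field with $\mathsf B(0)=0$ and $\mathbb E(\mathsf B(x)-\mathsf B(y))^2=|x-y|^{2h}$. Let $\mathfrak m$ be the $\sigma$-finite law of $b=a+\mathsf B$, with $a$ distributed according to Lebesgue measure. It is translation invariant.

If $p_\varepsilon$ is the centered Gaussian density of variance $\varepsilon$, then
$$\mathfrak m[p_\varepsilon(b(x))p_{\varepsilon'}(b(y))]=\big(2\pi(\varepsilon+\varepsilon'+|x-y|^{2h})\big)^{-1/2}.$$
So $p_\varepsilon(b(x))\,dx$ converges in $L^2(\mathfrak m)$, on test functions, to a measure $L$ carried by $\{b=0\}$, and
$$\mathfrak m[L(dx)L(dy)]=(2\pi)^{-1/2}|x-y|^{-h}\,dx\,dy. \tag{19}$$
For compact $K$ we have $\mathfrak m\{L(K)>0\}\le2\,\mathbb E\sup_K|\mathsf B|<\infty$. Hence $\mathfrak m[L(K)^\beta]<\infty$.

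Let $(w_i,L_i)$ be a Poisson process with intensity $w^{-1-\beta}dw\otimes\mathfrak m$. Then $Z=\sum_iw_iL_i$ is a stationary random measure with
$$\mathbb Ee^{-Z(f)}=\exp(-c\,\mathfrak m[L(f)^\beta]).$$
The map $b\mapsto\lambda^{-h}b(\lambda\cdot)$ sends $\mathfrak m$ to $\lambda^h\mathfrak m$ and $L$ to $\lambda^{h-d}L(\lambda\cdot)$. Since $d-h+h/\beta=H$, we get
$$Z(\lambda\cdot)\overset{\rm law}{=}\lambda^HZ. \tag{20}$$

The measure $Z$ is mixing. Indeed, $|u^\beta+v^\beta-(u+v)^\beta|\le(uv)^{\beta/2}$ for $u,v\geq0$. For bounded, compactly supported $f,g\ge0$, Hölder's inequality on $\{L(f)>0\}$ and (19) show that $\mathfrak m[(L(f)L(g(\cdot-z)))^{\beta/2}]\to0$ as $|z|\to\infty$. So the Laplace functional factorizes asymptotically.

*The chaos on $Z$.* Take the weights independent of $Z$, and use the notation of B.1 with $r=q$. Given $Z$, the measures $e^{S_t+dt}Z=e^{q\omega_t+Ht}Z$ form a positive martingale. Its limit is $N=\sum_iw_iN_i$, where $N_i$ is the corresponding limit for $L_i$.

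Let $N_i^v\le N_i$ be the limit obtained by keeping, at time $n$, only the points with $S_k\le v-2hk$ for all $k\le n$. By (14), the truncated densities have two-point function at most $C_v|x-y|^{2h-d}$ on bounded sets. By (19), this kernel is locally integrable for $L_i\otimes L_i$. So, given $L_i$, the convergence holds in $L^2$ and $N_i^v$ has no atoms. Moreover
$$\mathbb E[N_i^v\mid L_i]=\widehat{\mathbb P}(S_k\le v-2hk\text{ for all }k)\,L_i .$$
This increases to $L_i$ as $v\to\infty$, because the drift of $S$ is below $-2h$. Since $\mathbb E[N_i\mid L_i]\le L_i$, we get $N_i^v\uparrow N_i$. Thus $N$ is nontrivial and has no atoms.

We have $N=e^{q\omega_t}N^t$, where $N^t$ is the chaos built from $\omega_{t,\cdot}$ on the measure $e^{Ht}Z$. By (20), $N^t$ has the law of $N(e^t\cdot)$. So $N$ solves (1) with the weights $q\omega_t$. The measure $M$ defined by
$$\mathbb E[e^{-M(f)}\mid Z,N]=e^{-N(f^q)}$$
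therefore solves (1) with the weights $\omega_t$. Given $Z$, its restrictions to distant sets are independent. Since $Z$ is mixing, so is $M$.

If $q=1$, then $M=N$ has no atoms, whereas $M^*$ is purely atomic. If $q<1$, then $\sum_{x\in A}M(\{x\})^q=\infty$ whenever $N(A)>0$, whereas this sum is finite for $M^*$ because $q>\alpha$. In neither case does $M$ have the law of $YM^*$. ∎
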